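\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\ZZ{\mathbb Z}
\newcommand\EE{\mathbb E}
\newcommand\fA{\mathfrak A}
\newcommand\cB{\mathcal B}
\newcommand\cG{\mathcal G}
\newcommand\cR{\mathcal R}
\newcommand\cT{\mathcal T}
\newcommand\SI{\mathcal S_{\rm I}}
\newcommand\Sth{\mathcal S_{\rm th}}
\newcommand\ii{\mathrm i}
\newcommand\e{\mathrm e}
\newcommand\dd{\mathrm d}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
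\title{Approach to Equilibrium in Generic Limit-Periodic\\ Nearest-Neighbor Quantum Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
We study quantum spin systems on $\ZZ^d$, $d\ge2$, with bounded, time-independent, nearest-neighbor interactions and a fixed, sufficiently large number of qubits per site. The couplings are limits in the mean of periodic ones, and are therefore translation invariant in distribution. For a Baire-generic interaction of this class we prove three statements, at all energy densities. Every covariant stationary state is a mixture of thermal equilibrium states. Along a set of times of upper density one, the time averages of every ergodic initial state approach thermal equilibrium at the initial energy. Along a sequence of boxes, every eigenvector is thermal for all spatially averaged local observables. In particular, the energy is the only constant of the motion. The proof constructs a nearest-neighbor device of negligible volume that thermalizes a large array of finite systems, whatever the joint initial state of the array and the device.}

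\tableofcontents

\section{Introduction}

This paper addresses the large-time problem left open by the structural theory of approach to equilibrium of Jak\v si\'c, Pillet, Szczepanek and Tauber \cite{JPT,JPS}. That theory studies the limit points of time-averaged states, called \emph{dynamical steady states} (DSS). It reduces their thermal character to two questions about the model. Does a DSS have a local thermodynamic description? Is the energy the only constant of the motion? We answer both questions for generic members of a class of strictly local interactions.

We first introduce the notation needed to state the result. Each site of $\ZZ^d$ carries $q$ qubits. The spin algebra is $\fA$, its local subalgebras are $\fA_\Lambda$, and the translations are $\varphi^x$. Let
\[
\Omega=\varprojlim_L\ZZ^d/L\ZZ^d\supset\ZZ^d ,
\]
and let $\EE$ denote integration with respect to the Haar probability measure of this compact group. A function on $\Omega$ is \emph{periodic} if it depends only on $\xi\bmod L$ for some $L$.

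An \emph{interaction} is a family $\Phi=(\Phi_1,\dots,\Phi_d)$ of measurable maps $\Phi_i:\Omega\to\fA_{\{0,\mathbf e_i\}}$ whose values are self-adjoint and of norm at most one. Its local Hamiltonians are
\[
H_\Lambda(\xi)=\sum_{\{x,x+\mathbf e_i\}\subset\Lambda}\varphi^x(\Phi_i(\xi+x)).
\]
The interactions form a complete metric space $\cB$ for the norm per site $\|\Phi\|=\sum_i\EE\|\Phi_i\|$. This space is the completion of the periodic nearest-neighbor interactions with terms of norm at most one.

A \emph{covariant state} is a measurable family $(\nu_\xi)$ of states on $\fA$ with $\nu_{\xi+x}=\nu_\xi\circ\varphi^x$. It acts on observables $A\in L^1(\Omega,\fA)$ by $\nu(A)=\EE\,\nu_\xi(A(\xi))$. The set $\SI$ of covariant states contains all translation-invariant states. We denote by $\nu_t$ the evolution of $\nu$ under $\Phi$, and set $\bar\nu_T=T^{-1}\int_0^T\nu_t\,\dd t$. The specific entropy is $s(\nu)$. The specific energy is $e_\Phi(\nu)=\nu(E(\Phi))$, where $E(\Phi)=\sum_i\Phi_i$.

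A state is \emph{thermal} if it maximizes $s-\beta e_\Phi$ on $\SI$ for some $\beta\in\mathbb R$, or if it minimizes or maximizes $e_\Phi$ (the cases $\beta=\pm\infty$). We write $\Sth(\Phi)$ for the set of thermal states and $\Sth(\Phi,e)$ for those of energy $e$.

\begin{theorem}\label{main}
There is an absolute constant $q_0$ with the following property. For $d\ge2$ and $q\ge q_0$, there is a dense $G_\delta$ set $\cG\subset\cB$ such that every $\Phi\in\cG$ satisfies:
\begin{enumerate}[\bf(i)]
\item {\bf Ergodic hypothesis.} Every stationary state in $\SI$, and hence every DSS, is the barycenter of a probability measure on $\Sth(\Phi)$.
\item {\bf Approach to thermal equilibrium.} There is a set $\cT\subset(0,\infty)$ of upper density one, depending only on $\Phi$, such that for every ergodic $\omega\in\SI$, all limit points of $\bar\omega_T$ as $T\to\infty$ in $\cT$ belong to $\Sth(\Phi,e_\Phi(\omega))$.
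\item {\bf Strong eigenstate thermalization.} For almost every $\xi$ there are boxes $\Lambda_n$, all of whose sides tend to infinity, with the following property. Let $\psi_n$ be any normalized eigenvectors of $H_{\Lambda_n}(\xi)$ whose energies per site converge to $e$. Then every limit point of the functionals
\[
A\mapsto\frac1{|\Lambda_n|}\sum_x\langle\psi_n,\varphi^x(A(\xi+x))\psi_n\rangle
\]
belongs to $\Sth(\Phi,e)$. Here $A$ runs over the periodic local observables, and the sum runs over the translates supported in $\Lambda_n$.
\end{enumerate}
\end{theorem}

Ergodicity in (ii) refers to space translations; see Section~\ref{setting}. Every periodic state with decaying correlations is ergodic, pure product states included. No regularity of the states and no absence of phase transitions is assumed.

\begin{corollary}\label{cor}
Let $\Phi\in\cG$.
\begin{enumerate}[\bf(i)]
\item Suppose that $A\in L^1(\Omega,\fA)$ is self-adjoint and that $\nu_t(A)=\nu(A)$ for all $\nu\in\SI$ and all $t$. Then there are $c,c'\in\mathbb R$ such that $\nu(A)=c+c'e_\Phi(\nu)$ for all $\nu\in\SI$.
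\item If $\omega$ is ergodic and not thermal, then every DSS $\omega_+$ obtained along $\cT$ satisfies $s(\omega_+)>s(\omega)$.
\end{enumerate}
\end{corollary}

The last inequality is the subject of the question of Ruelle discussed in \cite{JPT,JPS}.

We now compare these results with earlier work. A statement of the type of Theorem~\ref{main}(i) is the unproved ergodicity assumption in the derivation of the Euler equations by Nachtergaele and Yau \cite{NY}. Part (iii) is the diagonal eigenstate thermalization hypothesis (ETH) of Deutsch and Srednicki \cite{Deu,Sre}, in the strong form that allows no exceptional eigenvector. See \cite{Huv} for its present status.

For translation-invariant Hamiltonians, weak forms of ETH and conditional thermalization theorems are known \cite{BKL,MAMW,Mor}. Shiraishi and Tasaki \cite{ST} proved thermalization of the particle density in a free fermion chain. Tsuji \cite{Tsu} proved strong ETH at infinite temperature for a family of Floquet circuits. The closest work is that of Ippoliti and Long \cite{IL}; see also \cite{Ipp}. They use a periodic Feynman--Kitaev clock to obtain local Hamiltonians whose eigenvectors, in the sector with a single clock particle, inherit infinite-temperature properties from a circuit.

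To the best of our knowledge, none of the three parts of Theorem~\ref{main} was previously known for a non-trivial time-independent Hamiltonian of finite range and finite on-site dimension on its full Hilbert space. We do not use the weak Gibbs and regularity conjectures of \cite{JPS}, which have been disproved in \cite{Pet,Wes}.

The theorem has the following limitations. It does not decide the problem for a given model, or for exactly translation-invariant finite-range interactions. Outside $\cT$, we do not exclude a DSS that mixes different temperatures. Part (iii) concerns a sequence of boxes and spatial averages. We obtain no rate of convergence.

The proof follows the category method of Oxtoby and Ulam \cite{OU}. We cut a given interaction into large identical blocks and couple these weakly to a device that thermalizes them. The device must have negligible volume. It must convert the incommensurate energy quanta of a block into one another. Since the theorem concerns all states, it must also work without being initialized. We meet the first requirement by sharing one controller among many blocks, and the second by using binary batteries. For the third, we construct a simulation of many-body terms that is valid in operator norm. The estimates close because the simulation costs a quasi-polynomial factor in time, while the precision of a battery is exponential in its length.

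Several tools are borrowed. The clock is Feynman's \cite{Fey}. Recursive perturbative gadgets come from \cite{KKR,OT,CMP}, where they act in a low-energy subspace. Communication through a single fermionic mode of an unpolarized chain appears in \cite{Yao}. We also use canonical paths \cite{JS} and random sets with small Fourier coefficients \cite{AR}.

The paper is organized as follows. Section~\ref{sec2} collects the kinematical facts and states the finite-volume result, Theorem~\ref{finite}. Section~\ref{sec3} constructs an energy-conserving circuit that thermalizes the blocks. Section~\ref{sec4} turns it into a nearest-neighbor Hamiltonian. Section~\ref{sec5} proves Theorem~\ref{main} and Corollary~\ref{cor}.

\section{Covariant quantum spin systems}\label{sec2}

\subsection{Setting}\label{setting}

See \cite{BR} for quantum spin systems and \cite{RS} for the covariant framework. The Pauli matrices of a qubit are $X,Y,Z$. On-site terms are counted as parts of bond terms.

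\paragraph{States.}
The periodic local observables are dense in $L^1(\Omega,\fA)$. With the topology of convergence on observables, $\SI$ is compact and convex. We metrize it by $\dist(\nu,\mu)=\sum_n2^{-n}|\nu(A_n)-\mu(A_n)|$, where $(A_n)$ is a total sequence of periodic local contractions. A periodic state or interaction on $\fA$ is identified with the periodic element of $\SI$ or $\cB$ that reproduces it at $\xi=0$.

Set $m_\ell(A)(\xi)=\ell^{-d}\sum_{x\in[0,\ell)^d}\varphi^x(A(\xi+x))$. We call $\omega\in\SI$ \emph{ergodic} if
\[
\lim_{\ell\to\infty}\omega\big((m_\ell(A)-\omega(A))^2\big)=0
\]
for every self-adjoint periodic local $A$.

\paragraph{Dynamics.}
For every $\xi$, the Hamiltonians $H_\Lambda(\xi)$ generate a dynamics $\tau_{\Phi,\xi}$ on $\fA$, and $(\nu_t)_\xi=\nu_\xi\circ\tau^t_{\Phi,\xi}$. For local $A$ and $|t|\le T$, Duhamel's formula and the Lieb--Robinson bound \cite{LR} give
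\[
\|\tau^t_{\Phi,\xi}(A)-\tau^t_{\Psi,\xi}(A)\|\le C_{A,T}\sum_{x,i}\e^{-|x|}\|(\Phi_i-\Psi_i)(\xi+x)\|.
\]
Integrating over $\xi$, we obtain for every $T$
\begin{equation}\label{cont}
\sup_{\nu\in\SI}\sup_{|t|\le T}\dist(\nu\circ\tau_\Phi^t,\nu\circ\tau_\Psi^t)\to0
\qquad\text{as }\|\Phi-\Psi\|\to0 .
\end{equation}

\subsection{Thermodynamic formalism}

Let $S$ be the von Neumann entropy. The function $\Lambda\mapsto\EE\,S(\nu_\xi|_{\fA_\Lambda})$ is translation invariant and subadditive. The specific entropy $s(\nu)$ is its limit per site along cubes, which is also the infimum. As in the translation-invariant case, $s$ is bounded and affine, and the tracial state is its only maximizer.

It is also upper semicontinuous. Indeed, by concavity and martingale convergence, $\EE\,S(\nu_\xi|_{\fA_\Lambda})$ is the infimum over $L$ of the continuous functions of $\nu$ obtained on replacing $\nu_\xi$ by its conditional expectation given $\xi\bmod L$.

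\begin{lemma}\label{thermo}
\begin{enumerate}[\bf(i)]
\item $\Sth(\Phi,e)$ is compact and convex. If $e$ is interior to the range of $e_\Phi$, it is the set of maximizers of $s$ among the states of energy $e$.
\item If $\Psi_n\to\Phi$, $\mu_n\in\Sth(\Psi_n)$ and $\mu_n\to\mu$, then $\mu\in\Sth(\Phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf(i)} The maximal entropy at energy $e$ is concave in $e$, so it has a supporting line of finite slope $\beta$ at every interior point. At an endpoint, all states of energy $e$ are thermal.

{\bf(ii)} The state $\mu_n$ maximizes $(1-|\theta_n|)s-\theta_ne_{\Psi_n}$ for some $\theta_n\in[-1,1]$. Pass to a subsequence along which $\theta_n$ converges. The claim follows from the upper semicontinuity of $s$, the continuity of $e_\Phi$, and the bound $|e_{\Psi_n}-e_\Phi|\le\|\Psi_n-\Phi\|$.
\end{proof}

\subsection{Blocks}

Fix $\varepsilon_0=1/100$. For $L\ge3$, call $Q=\{1,\dots,L-1\}^2\times\{0,\dots,L-1\}^{d-2}$ the \emph{interior}, and call the perimeter of the square $\{0,\dots,L\}^2\times\{0\}^{d-2}$ the \emph{frame}. The \emph{block} consists of all qubits in $Q$ and of one qubit at each site of the frame. The frame qubits are chosen so that the $L\ZZ^d$-translates of the block share no qubit. The four corner qubits of the frame are the \emph{ports}.

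\begin{definition}
Let $h$ be a nearest-neighbor Hamiltonian on the block. Suppose that its terms have norm at most $1$, and at most $\varepsilon_0$ on bonds meeting the frame. We call $h$ \emph{admissible} if:
\begin{enumerate}[\bf(a)]
\item its eigenvalues $E_1<\dots<E_D$ are simple, and $E_{j+1}-E_j\le\varepsilon_0/10$;
\item each port carries a self-adjoint operator $a$ whose matrix in the eigenbasis $(|j\rangle)$ of $h$ has distinct diagonal entries and non-zero off-diagonal entries.
\end{enumerate}
We denote by $\Psi_h\in\cB$ the interaction formed by the $L\ZZ^d$-translates of $h$.
\end{definition}

For $a$ as in (b), set $r_j=(1+a_{jj}^2)^{1/2}$. For $\sigma=\pm$, let $\chi_{j\sigma}$ be a real unit eigenvector of $Z+a_{jj}X$ with eigenvalue $\sigma r_j$. We shall use two elementary facts. First, the $2D$ numbers
\begin{equation}\label{read}
\langle\chi_{j\sigma},(Z+\ii X)\chi_{j\sigma}\rangle=\sigma(1+\ii a_{jj})/r_j
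\end{equation}
are distinct and of modulus one. Second, for $j\ne j'$, the vectors $\chi_{j\sigma}$ and $\chi_{j'\sigma'}$ are neither parallel nor orthogonal.

\begin{proposition}\label{dense}
For every $n$, the interactions $\Psi_h$ with $h$ admissible and $L$ divisible by $n!$ are dense in $\cB$.
\end{proposition}

\begin{proof}
Any interaction can be approximated by one that has some period $\ell$, has terms of norm less than one, and does not couple different cubes of the tiling by $[0,\ell)^d$. Let $L$ be a large multiple of $\ell\,n!$. Let $h_0$ be the Hamiltonian of this interaction in $Q$, plus $(\varepsilon_0/20)|1\rangle\langle1|$ on each frame qubit. The first part is a sum of decoupled operators of norm at most $d\ell^d$, so its spectral gaps are at most $2d\ell^d$. For large $L$ the second part fills these gaps, and all gaps of $h_0$ are at most $\varepsilon_0/20$.

It remains to show that simplicity of the spectrum and (b) hold for arbitrarily small perturbations of $h_0$. For each port, these are open conditions on $(h,a)$. Eigenvalues and eigenvectors can be chosen analytic along any real line of self-adjoint matrices. The conditions are therefore dense as soon as one pair $(h,a)$ satisfies them.

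List the qubits of the block so that consecutive ones lie on equal or adjacent sites and the last one is the given port. We add them one at a time, starting from $(h,a)=(Z,Z+X)$. Given a good pair $(h,a)$, add a qubit and set $h'=h+g(Z+aX)$. For small $g>0$, the spectrum of $h'$ is simple, with eigenvectors $\psi_{j\sigma}=|j\rangle\otimes\chi_{j\sigma}+O(g)$. For an operator $A$ on the new qubit and $j\neq j'$, first-order perturbation theory gives
\[
\langle\psi_{j\sigma},A\psi_{j'\sigma'}\rangle=\frac{g\,a_{jj'}}{E_{j'}-E_j}\langle\chi_{j\sigma},[A,X]\chi_{j'\sigma'}\rangle+O(g^2).
\]
This is non-zero for $A=Z$, since $[Z,X]=2\ii Y$ and the two real vectors are not parallel. Next, $\langle\psi_{j+},Y\psi_{j-}\rangle\ne0$. Finally, by \eqref{read}, any two eigenvectors give different expectations to $X$ or to $Z$. Each condition in (b) thus excludes only a proper subspace of the self-adjoint $A$, and some pair $(h',A)$ is good.
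\end{proof}

For $e\in[E_1,E_D]$, let $\rho_e$ be the Gibbs density matrix of $h$ with mean energy $e$ and inverse temperature in $[-\infty,\infty]$. It depends continuously on $e$. The next theorem is the core of the paper.

\begin{theorem}\label{finite}
There is an absolute constant $q_0$ such that the following holds for $q\ge q_0$. Let $h$ be admissible and $\epsilon>0$. There exist
\begin{itemize}
\item a box $\Lambda$, with sides divisible by $L$, containing $N$ translates of the block by vectors of $L\ZZ^d$, where $NL^d\ge(1-\epsilon)|\Lambda|$;
\item a nearest-neighbor Hamiltonian $H\in\fA_\Lambda$ with terms of norm at most one, which agrees with the translates $h^{(1)},\dots,h^{(N)}$ of $h$ inside the interiors;
\item a time $T_0$,
\end{itemize}
such that for every state $\omega$ on $\fA_\Lambda$ and every $T\ge T_0$,
\begin{equation}\label{fin}
\Big\|\frac1N\sum_{i=1}^N\bar\omega_T^{(i)}-\int\rho_e\,\mathsf m(\dd e)\Big\|_1\le\epsilon .
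\end{equation}
Here $\bar\omega_T$ is the time average under $H$, $\bar\omega_T^{(i)}$ is its density matrix on the $i$-th block, and $\mathsf m$ is the distribution of $N^{-1}\sum_ih^{(i)}$ in $\bar\omega_T$.
\end{theorem}

\section{An energy-conserving circuit}\label{sec3}

In this section and the next, $h$ is fixed and $k\to\infty$ through powers of $4$. Constants $c,C>0$ may depend on $h$, but not on $k$. We set
\begin{equation}\label{param}
K=\sqrt k,\qquad \kappa=\exp(-k^{1/4}),\qquad g=\kappa^2 .
\end{equation}

\subsection{Gates}\label{gates}

\paragraph{Probes.}
Give each block an additional qubit, its \emph{probe}. Let $a$ be the operator of one fixed port, and let $\bar a=\sum_ja_{jj}|j\rangle\langle j|$. The block with its probe has the Hamiltonian $h+g(Z+\bar aX)$. Its \emph{levels} are $(j,\sigma)$, with eigenvectors $|j\rangle\otimes\chi_{j\sigma}$ and energies $E_j+g\sigma r_j$.

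A \emph{transition} $\alpha$ is a pair of levels $\alpha^-=(j,\sigma)$, $\alpha^+=(j+1,\sigma)$. Its energy difference is $\Delta_\alpha=\delta_\alpha+O(g)$, where $\delta_\alpha=E_{j+1}-E_j$.

\paragraph{The array.}
Let $m\ge4D^2$ be a power of two, and set $G=k^{27}$, $R=mG$ and $N=kR$. Arrange $N$ blocks in a planar array of $k$ columns and $R$ rows. Divide it into $G$ \emph{groups} of $m$ consecutive rows. For any two adjacent blocks there is a \emph{swap gate}, which exchanges their levels.

\paragraph{Stations.}
Each row ends in a \emph{station}, which serves two transitions. All groups are built alike, and in each group every pair of transitions is served by some station. A station contains a \emph{battery} of $K$ qubits $b_1,\dots,b_K$, whose energy, or \emph{charge}, is $\varepsilon_0\sum_lb_l2^{-l}$.

For each of its two transitions $\alpha$, let $\tilde\Delta_\alpha=\varepsilon_0\sum_{l=1}^Kw_l2^{-l}$ be the truncated binary expansion of $\Delta_\alpha$. The station contains a chain of qubits for $\alpha$, called \emph{tokens}. An empty token has energy zero. When full, the token $(0,0)$ has energy $\Delta_\alpha$, and the token $(l,c)$, with $1\le l\le K$ and $c\in\{0,1\}$, has energy
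\[
\varepsilon_0\Big(\sum_{l<n\le K}w_n2^{-n}-c\,2^{-l}\Big).
\]
The chain has the following gates. Each exchanges the two indicated configurations and fixes the others.
\begin{itemize}
\item The \emph{entry gate} acts on the last block of the row and on the token $(0,0)$. It exchanges $(\alpha^+,\text{empty})$ and $(\alpha^-,\text{full})$.
\item There is a \emph{carry gate} for each $1\le l\le K$ and all bits with $b+w_l+c'=b'+2c$, where $c=0$ if $l=1$. It acts on the tokens $(l-1,c)$, $(l,c')$ and on $b_l$. It exchanges $(\text{full},\text{empty},b)$ and $(\text{empty},\text{full},b')$.
\item The \emph{exit gate} flips the token $(K,0)$.
\end{itemize}

Let $H_0$ be the sum of the Hamiltonians of all blocks with probes, batteries and tokens. Its product eigenvectors are the \emph{configurations}. Every gate is an involution of the set of configurations. The carry gates with $l=1$ conserve $H_0$ up to $2^{-K}$, and all other gates conserve it exactly.

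For a probability vector $p$ on $\{1,\dots,D\}$, viewed as a diagonal matrix, set
\[
e(p)=\sum_jp_jE_j,\qquad f(p)=\|p-\rho_{e(p)}\|_1 .
\]
For a configuration of a group, $f$ denotes the value of this function at the empirical distribution of $j$ in the group. For a configuration of the whole array, the corresponding quantity is denoted by $F$. As an operator, $F$ is a function of the $h^{(i)}$, and $0\le F\le2$.

\subsection{Detailed balance}

Let $\mathcal U$ be the set of gates acting inside one group. We have $|\mathcal U|\le Ck$, and a group has at most $\e^{Ck}$ configurations.

\begin{lemma}\label{balance}
Let $\mu_k$ be probability measures on the configurations of a group such that $\|\mu_k-U\mu_k\|_1\le Ck^{-3}$ for all $U\in\mathcal U$. Then $\mu_k(f)\to0$.
\end{lemma}

\begin{proof}
Say that a partially defined injection $\pi$ \emph{almost preserves} $\mu=\mu_k$ if
\[
\sum_{\zeta\in\operatorname{Dom}\pi}|\mu(\zeta)-\mu(\pi\zeta)|=o(1).
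\]
This property passes to restrictions, inverses, and compositions of a fixed number of maps.

\emph{Step 1: addition.} Fix a station serving $\alpha$. Let $\pi$ lower the last block of its row from $\alpha^+$ to $\alpha^-$, add $\tilde\Delta_\alpha$ to the charge, and change nothing else. It is defined when the block is at level $\alpha^+$ and the new charge is less than $\varepsilon_0$. The old digits $b_l$, the new digits $b'_l$ and the carries $c_l$ satisfy
\begin{equation}\label{carry}
b_l+w_l+c_l=b'_l+2c_{l-1},\qquad c_K=c_0=0 .
\end{equation}
Let $U_0$ be the entry gate, $U_1,\dots,U_K$ the carry gates given by \eqref{carry}, and $U_{K+1}$ the exit gate. We use $U_l$ to fill the token $(l,c_l)$ and $U_{l+1}$ to empty it.

Cut $\{0,\dots,K+1\}$ between $l$ and $l+1$ whenever this token is initially empty. Treat the resulting intervals from left to right, and apply the gates of each interval from right to left. An empty token is then filled before it is emptied, and a full token is emptied before it is filled. Hence every gate acts as intended, all tokens are restored, and the path ends at $\pi\zeta$.

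At any step of this path, the indices already used and the next index are described by three integers in $\{0,\dots,K+1\}$. These integers and the current configuration determine $\zeta$. Indeed, for each $l$ we know one of $b_l,b_l'$, and we know which one. Starting from $c_K=0$, relation \eqref{carry} then determines all digits and carries, and hence all the gates. Therefore
\[
\sum_\zeta|\mu(\zeta)-\mu(\pi\zeta)|\le(K+2)^3\sum_{U\text{ in the station}}\|\mu-U\mu\|_1\le CK^4k^{-3}=o(1).
\]

\emph{Step 2: reactions.} Every permutation of the blocks of a group is a product of at most $Ck^2$ swaps. Symmetrizing $\mu$ over these permutations thus changes it by $o(1)$, and does not change $\mu(f)$. We may assume that $\mu$ is symmetric. Step 1 then applies to every block of the group.

Fix a station serving $\alpha$ and $\alpha'$, and an integer $n\ge1$. Choose integers $n_\pm\ge0$ with
\[
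0<\pm(n_\pm\delta_{\alpha'}-n\delta_\alpha)\le\varepsilon_0/10 .
\]
Let $\mathcal E_+$ be the event that the charge of this station is less than $\varepsilon_0/2$, and let $\mathcal E_-$ be its complement. On $\mathcal E_\pm$, consider the reaction that raises $n$ specified blocks from $\alpha^-$ to $\alpha^+$, lowers $n_\pm$ other specified blocks from $\alpha'^+$ to $\alpha'^-$, and adjusts the charge accordingly. For large $k$ the final charge lies in $[0,\varepsilon_0)$.

The single moves can be ordered so that all intermediate charges do too. Lower a block when the charge is below $\varepsilon_0/2$, and raise one otherwise. Once only one kind of move remains, the charge varies monotonically. The number of possible orders is independent of $k$, so the reaction almost preserves $\mu$.

\emph{Step 3: the limit.} Let $P$ be the empirical distribution of the levels $(j,\sigma)$. Pass to a subsequence along which $P$ and the indicators of the events $\mathcal E_\pm$ converge jointly in law. A reaction changes $P$ by $O(1/k)$. By symmetry, given $P$ and the charges, any fixed number of blocks are asymptotically independent with law $P$. Testing Step 2 against non-negative continuous functions of $P$ gives, almost surely in the limit,
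\[
\operatorname{Prob}(\mathcal E_\pm\mid P)\,P(\alpha^-)^nP(\alpha'^+)^{n_\pm}\le P(\alpha^+)^nP(\alpha'^-)^{n_\pm}.
\]
For one of the two signs the first factor is at least $1/2$. Take roots of order $n\delta_\alpha$ and let $n\to\infty$. This yields
\[
P(\alpha^-)^{1/\delta_\alpha}P(\alpha'^+)^{1/\delta_{\alpha'}}\le P(\alpha^+)^{1/\delta_\alpha}P(\alpha'^-)^{1/\delta_{\alpha'}} .
\]
Exchanging $\alpha$ and $\alpha'$ gives equality. Thus the vectors $(P(\alpha^-)^{1/\delta_\alpha},P(\alpha^+)^{1/\delta_\alpha})$ are all multiples of a single vector $(1,\e^{-\beta})$, $(1,0)$ or $(0,1)$. In each case the $j$-marginal of $P$ is a Gibbs distribution, with $\beta\in[-\infty,\infty]$, and $f$ vanishes on it.
\end{proof}

\begin{lemma}\label{word}
There is a word of length $k^{10}$ in $\mathcal U\cup\{1\}$ such that the average of $f$ along its trajectory is $o(1)$, uniformly in the initial configuration.
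\end{lemma}

\begin{proof}
At each step, choose $U\in\mathcal U$ uniformly and apply it with probability $1/2$. Let $\mu_t$ be the law at time $t$. By concavity and Pinsker's inequality, the Shannon entropy increases in one step by at least $(8|\mathcal U|)^{-1}\sum_U\|\mu_t-U\mu_t\|_1^2$. Its total increase is at most $Ck$. Hence the mean of $\mu_t$ over an epoch of $k^8$ steps satisfies the hypothesis of Lemma~\ref{balance}.

The expected average of $f$ over an epoch is therefore at most some $\epsilon_k\to0$, from any starting point. By Azuma's inequality, the average over $k^2$ epochs exceeds $\epsilon_k+k^{-1/4}$ with probability at most $\exp(-k^{3/2}/8)$. A union bound over the $\e^{Ck}$ starting points completes the proof.
\end{proof}

\subsection{The program}

We now thermalize the whole array by a program whose description is much shorter than $N$.

\paragraph{Locations and labels.}
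Every gate is placed on the lattice line that runs along the upper side of a row. A horizontal swap sits at the common upper corner of its two blocks. A vertical swap sits at the upper left corner of the lower block. In the top row, the identity takes the place of the vertical swaps. A station occupies $K+1$ consecutive sites of the line, starting at the upper right corner of the last block. Its $l$-th site carries the qubits and gates of index $l$.

A gate \emph{location} $\lambda$ in the row $y$ is determined by $56$ \emph{labels} $\lambda_1,\dots,\lambda_{56}$. The \emph{column label} gives the horizontal coordinate and distinguishes the gates at one site. The \emph{row labels} are $y\bmod m$ and the $54$ digits of $\lfloor y/m\rfloor$ in base $\sqrt k$.

A \emph{program} has $S$ steps, where $S$ is a power of two. Step $s$ has a location $\lambda(s)$. It applies either the gate at that location or the identity, and we denote the chosen operator by $U_s$. Its \emph{type} is one of the following: identity, horizontal swap, vertical swap, entry gate of a given $\alpha$, or carry/exit gate.

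Write $s$ in binary. A \emph{subcube} is a set of steps obtained by fixing some bits. We call the program \emph{succinct} if, for the type and for each label, there is a partition of the steps into at most $k^{12}$ subcubes on which it is constant.

\begin{proposition}\label{program}
There is a succinct program with $S\le k^C$ such that, uniformly in the configuration $\zeta$,
\[
\frac1S\sum_{s=0}^{S-1}F(U_{s-1}\cdots U_0\zeta)=o(1).
\]
\end{proposition}

\begin{proof}
By Hoeffding's inequality, a random choice gives integers $0\le\eta^n_x<R$, for $0\le n,x<k$, such that
\[
\Big|\frac1k\sum_n\exp\big(2\pi\ii\theta(\eta^n_x-\eta^n_{x'})/R\big)\Big|\le k^{-1/4}
\qquad(x\ne x',\ \theta=1,\dots,R-1).
\]
Fix $\zeta$, and let $\bar e$ be the mean of $E_j$ over all blocks. Let $\phi_x(y)$ be the value of $E_j$ at the block $(x,y)$, minus its mean over the column $x$. Shift each column $x$ cyclically by $\eta_x^n$. The mean over the row $y$ becomes $\bar e+k^{-1}\sum_x\phi_x(y+\eta_x^n)$. By Parseval's identity,
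\begin{equation}\label{sample}
\frac1{kR}\sum_{n,y}\Big|\frac1k\sum_x\phi_x(y+\eta_x^n)\Big|^2\le Ck^{-1/4}.
\end{equation}

For each $n$ the program performs a \emph{run}, followed by the same run in reverse order. Since the gates are involutions, every run starts from $\zeta$. The steps of a run are the triples $(t,\Gamma,i)$ in lexicographic order, with $t<k^{10}$, $\Gamma<G$ and $i<2kR^2$. Such a step applies the $t$-th letter of the word of Lemma~\ref{word} to the group $\Gamma$ if $i$ is maximal. Otherwise it idles at the same location.

The first $kR^2$ steps of the run are an exception. We index them by $(x,\eta,y)$, with $x<k$ and $\eta,y<R$. They are located at the vertical swap of the block $(x,y)$, and they apply it if $\eta<\eta_x^n$. A sweep over $y$ shifts a column by one, so these steps perform the shifts above.

The length is $S=2k\cdot k^{10}G\cdot2kR^2$. Reversing a run complements the bits of its index. An initial interval, or the complement of a subcube, is a disjoint union of $O(\log k)$ subcubes. Hence $k^{11}(\log k)^C$ subcubes suffice for the type and for each label.

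The shifts occupy a fraction $o(1)$ of a run. Let $p_\Gamma$ be the empirical distribution of $j$ in the group $\Gamma$ during the rest of the run. By Lemma~\ref{word}, the time average of $f(p_\Gamma)$ is $o(1)$. The stations of a group hold an energy $O(1)$. By conservation of $H_0$, the quantity $e(p_\Gamma)$ therefore varies by $O(k^{-1}+g+k^{10}2^{-K})$. By \eqref{sample}, the average of $|e(p_\Gamma)-\bar e|$ over $n$ and $\Gamma$ is $o(1)$. Since $e\mapsto\rho_e$ is uniformly continuous, the average of $\|p_\Gamma-\rho_{\bar e}\|_1$ over all steps and groups is $o(1)$. The empirical distribution of the array is $G^{-1}\sum_\Gamma p_\Gamma$, and the claim follows.
\end{proof}

\section{From the circuit to a nearest-neighbor Hamiltonian}\label{sec4}

We now add \emph{auxiliary} qubits, on which $F$ and $H_0$ act trivially. For a Hamiltonian $H$, set
\[
\cR_T(H)=\Big\|\frac1T\int_0^T\e^{\ii tH}F\e^{-\ii tH}\dd t\Big\| .
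\]
This is an operator norm, so it controls all initial states of all qubits. A shift of the time interval shows that $\cR_T(-H)=\cR_T(H)$. Hence
\begin{equation}\label{sign}
\cR_T(\Sigma\otimes H)=\cR_T(H)
\end{equation}
for every self-adjoint unitary $\Sigma$ on new qubits.

\subsection{The clock}

Add a register of $\log_2S$ qubits with basis $(|s\rangle)$, and set
\[
\mathsf S=\sum_{s<S-1}|s+1\rangle\langle s|,\qquad \mathbf U=\sum_s|s\rangle\langle s|\otimes U_s,\qquad H_{\rm cl}=\mathsf S\mathbf U+(\mathsf S\mathbf U)^* .
\]

\begin{lemma}\label{clock}
$\cR_{S^3}(H_{\rm cl})=o(1)$.
\end{lemma}

\begin{proof}
Conjugate by $\sum_s|s\rangle\langle s|\otimes U_{s-1}\cdots U_0$. Then $H_{\rm cl}$ becomes $\mathsf S+\mathsf S^*$. The operator $F$ becomes the direct sum over $\zeta$ of the diagonal matrices $F_\zeta(s)=F(U_{s-1}\cdots U_0\zeta)$.

The eigenvalues of $\mathsf S+\mathsf S^*$ are separated by $cS^{-2}$, and its normalized eigenvectors satisfy $|\phi(s)|^2\le2/S$. In this eigenbasis, the diagonal entries of $F_\zeta$ are $o(1)$ by Proposition~\ref{program}. The time average of the off-diagonal part has Hilbert--Schmidt norm at most $CS^{5/2}/T$.
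\end{proof}

A gate may act on entire blocks. We express it through operators on ports, probes and stations. An operator $V$ has \emph{frequency} $\varpi$ for a Hamiltonian $M$ if $[M,V]=\varpi V$. We denote by $\overline V$ the component of $V$ with frequency zero for $H_0$.

By \eqref{read}, the operator $u=\overline{Z+\ii X}$ of a probe is \emph{unitary}, and it takes distinct values on the levels of its block. This is the purpose of the probes. We attach to each location two unitaries $u,u'$ and a self-adjoint operator $v$, as follows.
\begin{itemize}
\item For a swap, $u$ and $u'$ belong to the two blocks, and $v=\overline{a\otimes a'+Y\otimes Y'}$. Here $a,a'$ act on the two ports at that location, and $Y,Y'$ on the two probes.
\item For an entry gate, $u$ belongs to the block, $u'$ is the $Z$ of the token, and $v=\overline{a\otimes X}$. Here $a$ acts on the port and $X$ on the token.
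\item For the other gates, $u=u'=1$ and $v$ is the gate itself.
\end{itemize}

In the first two cases, $v$ has a non-zero matrix element, independent of $k$, between any two distinct configurations exchanged by the gate. For a swap, this element comes from $a\otimes a'$ if the two values of $j$ differ, and from $Y\otimes Y'$ if they agree. The projections onto the local configurations are polynomials in $u,u'$. Consequently, $U_s$ is a linear combination of the words
\begin{equation}\label{words}
u^{n_1}u'^{\,n_2}\qquad\text{and}\qquad u^{n_1}u'^{\,n_2}\,v\,u^{n_3}u'^{\,n_4},\qquad0\le n_i<2D,
\end{equation}
with coefficients that depend only on the type of the step.

Write $A_{1\lambda},\dots,A_{5\lambda}$ for $\Re u,\Im u,\Re u',\Im u',v$ at the location $\lambda$. Let $\hat A_{r\lambda}$ be the same operators with the bars removed. The frequencies removed by the bars have the form $\varpi+g\varpi'$, with $(\varpi,\varpi')$ in a fixed finite set. For large $k$, therefore,
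\begin{equation}\label{freq}
\text{all $H_0$-frequencies of $\hat A_{r\lambda}-A_{r\lambda}$ have modulus at least $cg$},\qquad
\|[H_0,A_{r\lambda}]\|\le C2^{-K}.
\end{equation}

\subsection{Perturbation theory in operator norm}

\begin{lemma}\label{elim}
Let $M,W,\Theta$ be self-adjoint, and let $V=\ii[M,\Theta]$. Then
\[
\|\e^{\ii t(M+V+W)}-\e^{\ii t(M+W)}\|\le2\|\Theta\|\big(1+|t|(\|V\|+\|W\|)\big).
\]
If a self-adjoint $V$ is a sum of operators $V_n$ with non-zero frequencies $\varpi_n$ for $M$, then such a $\Theta$ exists, with $\|\Theta\|\le\sum_n\|V_n\|/|\varpi_n|$.
\end{lemma}

\begin{proof}
We have $\e^{\ii\Theta}M\e^{-\ii\Theta}=M-\int_0^1\e^{\ii r\Theta}V\e^{-\ii r\Theta}\dd r$. Thus $\e^{\ii\Theta}(M+V+W)\e^{-\ii\Theta}$ differs from $M+W$ by at most $2\|\Theta\|(\|V\|+\|W\|)$. Duhamel's formula gives the estimate. For the last claim, take $\Theta=\sum_nV_n/(\ii\varpi_n)$.
\end{proof}

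The next lemma produces commutators, whatever the state of the added qubits.

\begin{lemma}\label{gadget}
Let $H=W+\sum_{j=1}^J\ii[A_j,B_j]$, where $W,A_j,B_j$ are self-adjoint. Suppose that their norms and $J$ are at most $k^{C_0}$. Add $J$ qubits and set
\begin{equation}\label{gad}
H'=\sum_{j=1}^J\Big(jZ_j+\sqrt j\,\big(\theta^3A_jX_j+\theta^2B_jY_j\big)-\tfrac12\theta^4B_j^2Z_j\Big)+\tfrac12\theta^5W .
\end{equation}
There is $C_1$, depending only on $C_0$, such that for $T\ge1$ and $\theta=(kT)^{-C_1}$,
\[
\cR_{2T/\theta^5}(H')\le\cR_T(H)+1/k .
\]
\end{lemma}

\begin{proof}
In this proof, the $O$-terms contain factors $k^C$ with $C$ depending only on $C_0$. Set
\[
M=\sum_jjZ_j,\qquad V=\sum_j\sqrt j\,(\theta^3A_jX_j+\theta^2B_jY_j),\qquad
\Theta=\sum_j\frac{\theta^3A_jY_j-\theta^2B_jX_j}{2\sqrt j}.
\]
Then $\ii[M,\Theta]=V$, so
\[
\e^{\ii\Theta}(M+V)\e^{-\ii\Theta}=M+\tfrac\ii2[\Theta,V]+O(\theta^6).
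\]
The same conjugation changes the other terms of $H'$ by $O(\theta^6)$. The terms of $\frac\ii2[\Theta,V]$ with equal indices add up to
\[
\frac12\sum_j\Big((\theta^6A_j^2+\theta^4B_j^2)Z_j+\theta^5\,\ii[A_j,B_j]\Big).
\]
The terms with indices $j\ne j'$ are $O(\theta^4)$ and have the non-zero frequencies $\pm2j\pm2j'$ for $M$. We remove them by Lemma~\ref{elim} and obtain
\[
\|\e^{\ii tH'}-\e^{\ii t(M+\theta^5H/2)}\|=O(\theta^2+|t|\theta^6).
\]
This is $O(\theta T)$ for $|t|\le2T/\theta^5$. The lemma follows, since $M$ commutes with $H$ and $F$.
\end{proof}

\subsection{Reduction to few-body terms}

Call an operator \emph{central} if it acts only on auxiliary qubits.

\begin{proposition}\label{few}
There are a time $T_1\le\exp((\log k)^C)$ and a Hamiltonian
\begin{equation}\label{H1}
H_1=\sum_\lambda\sum_{r=1}^5c_{r\lambda}\,\tau X_r\Big(\prod_{n=1}^{56}X_{n,\lambda_n}\Big)A_{r\lambda}+H_{\rm c}
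\end{equation}
such that $\cR_{T_1}(H_1)=o(1)$ and the following hold.
\begin{enumerate}[\bf(i)]
\item The coefficients are real, and $|c_{r\lambda}|\le k^C$. The Pauli matrices $\tau,X_1,\dots,X_5$ act on six auxiliary qubits. The matrix $X_{n,y}$ acts on an auxiliary \emph{label qubit}, one for each value $y$ of the $n$-th label.
\item $H_{\rm c}$ is the sum of at most $k^{25}$ \emph{families} of at most $(\log k)^C$ central terms. Each term has norm at most $k^C$ and acts on at most four qubits.
\item Apart from the label qubits and $O(\log k)$ \emph{common} qubits, every auxiliary qubit occurs only in the terms of one family.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{gadget} repeatedly, and call each application a \emph{round}. A \emph{product operator} is a tensor product of one-qubit contractions on auxiliary qubits. The shift $\mathsf S$ is a sum of $\log_2S$ product operators. The projection onto a subcube is a product operator.

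\emph{Step 1: splitting the words.} Set $\mathbf u=\sum_s|s\rangle\langle s|\otimes u_{\lambda(s)}$, and define $\mathbf u'$, $\mathbf v$ and $\mathbf A_r$ in the same way. The operators $\mathbf u$ and $\mathbf u'$ are unitary. We have $\mathbf U=\sum_wC_ww$, where $w$ runs over the words \eqref{words} in $\mathbf u,\mathbf u',\mathbf v$. Each $C_w$ is a linear combination of at most $k^{12}$ subcube projections, with bounded coefficients.

Add two qubits, with matrix units $\mathsf e_{ab}$, $1\le a,b\le4$. Put $\langle w\rangle_{ab}=w\otimes\mathsf e_{ab}+w^*\otimes\mathsf e_{ba}$. For distinct $a,b,c$,
\begin{equation}\label{stein}
\langle ww'\rangle_{ac}=\ii\big[\langle w\rangle_{ab},\langle-\ii w'\rangle_{bc}\big].
\end{equation}
By \eqref{sign}, we may replace $H_{\rm cl}$ by
\[
H_{\rm cl}\otimes(\mathsf e_{12}+\mathsf e_{21}+\mathsf e_{34}+\mathsf e_{43})
=\sum_{ab\in\{12,21,34,43\}}\ \sum_w\langle\mathsf SC_w\,w\rangle_{ab}.
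\]
In the first round, we use \eqref{stein} to split off the factors $\mathsf SC_w$, which go into the operators $B_j$. In each following round, we split off one unitary letter from an end of each remaining word. This letter again goes into $B_j$. The factors $X_j$ produced by earlier rounds stay with the rest of the word.

In all these rounds $B_j^2$ is central. For the unitary letters, this is because $\langle\mathbf u\rangle_{ab}^2=\langle\mathbf u'\rangle_{ab}^2=\mathsf e_{aa}+\mathsf e_{bb}$. The new terms $B_jY_j$ contain at most one letter and are not split further. After a bounded number of rounds, the Hamiltonian has the form
\[
\sum_{r=1}^5\mathbf A_rD_r+D_0 .
\]
Here all $D_r$ are central and self-adjoint, and $D_1,\dots,D_5$ act on boundedly many qubits outside the clock.

\emph{Step 2: splitting off the coefficients.} Multiply the Hamiltonian by a Pauli matrix $\tau$ on a new qubit, using \eqref{sign}. For any Pauli matrix $\tau$, the other two can be ordered as $\tau',\tau''$ so that
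\begin{equation}\label{pauli}
\tau AB=\ii\big[\tau'A,\tfrac12\tau''B\big]
\end{equation}
for all commuting self-adjoint $A,B$ acting on other qubits. Apply one round with $A=\mathbf A_r$ and $B=D_r$. The non-central part of the Hamiltonian becomes $\tau'\sum_rc_rX_r\mathbf A_r$.

\emph{Step 3: splitting off the labels.} Let $\Pi_{n,y}$ be the projection onto the steps whose $n$-th label is $y$. Then $\mathbf A_r=\sum_\lambda\big(\prod_n\Pi_{n,\lambda_n}\big)A_{r\lambda}$.

For $n=1,\dots,56$ in turn, write the non-central part as $\tau\sum_yW_y\Pi_{n,y}$, where $\tau$ is the current Pauli matrix. The operator $W_y$ collects the locations with $\lambda_n=y$. It is self-adjoint and commutes with $\Pi_{n,y}$. Apply one round, using \eqref{pauli} with $A=W_y$ and $B=\Pi_{n,y}$. In the non-central part, this replaces $\Pi_{n,y}$ by a multiple of $X_{n,y}$. After $56$ rounds, that part has the form in \eqref{H1}.

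\emph{Step 4: splitting the central terms.} The central part is now a real linear combination of \emph{monomials} $\tau\Re O$. Here $\tau$ is a Pauli matrix on some qubit, and $O$ is a product operator on $w\le C\log k$ other qubits. There are at most $Ck^{24}(\log k)^2\le k^{25}$ monomials, the largest contribution coming from the squares $B_j^2$ of the first round. Each monomial starts a family.

If $w>3$, split $O=O_1\otimes O_2$ into halves and write
\[
\Re O=\Re O_1\Re O_2-\Re(\ii O_1)\Re(\ii O_2).
\]
Apply \eqref{pauli} to both products, for all such monomials in a single round. By \eqref{gad}, each monomial is replaced by boundedly many monomials with $w'\le\lceil w/2\rceil+1$. In these, a Pauli matrix of a new qubit plays the role of $\tau$. The new qubits occur only in that family. After $O(\log\log k)$ rounds we have $w\le3$, and each family has at most $(\log k)^C$ terms.

Throughout, the number of terms and their norms are bounded by a fixed power of $k$. Each round replaces $T$ by at most $(kT)^C$ and adds at most $1/k$ to $\cR$. There are $O(\log\log k)$ rounds in all, so Lemma~\ref{clock} gives the bounds on $T_1$ and $\cR_{T_1}(H_1)$.
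\end{proof}

\subsection{Wires}

The terms of $H_1$ involve distant qubits. We replace each auxiliary qubit and each probe by a chain that is accessible along its entire length.

Let $n$ be odd. A \emph{wire} is a chain of $n$ \emph{rungs} of two qubits each. The Jordan--Wigner transformation provides Majorana operators $\gamma_r^a$, for $1\le r\le n$ and $1\le a\le4$. An even product of Majorana operators on one rung, or on two consecutive rungs, acts only on those rungs. Set
\[
H_{\rm wire}=\frac\ii2\sum_{a=1}^3J_a\sum_{r=1}^{n-1}\gamma_r^a\gamma_{r+1}^a .
\]
Then $[H_{\rm wire},\gamma_r^a]=\ii J_a(\gamma_{r-1}^a-\gamma_{r+1}^a)$ for $a\le3$, with $\gamma^a_0=\gamma^a_{n+1}=0$. The normal modes of species $a$ have frequencies $2J_a\cos(\pi p/(n+1))$, for $1\le p\le n$. Exactly one frequency vanishes, and the others have modulus at least $cJ_a/n$. The zero mode is
\[
\gamma^a_*=\sqrt{\tfrac2{n+1}}\sum_{r\text{ odd}}\gamma^a_r .
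\]
The operators
\[
X=-\ii\gamma_*^2\gamma_*^3,\qquad Y=-\ii\gamma_*^3\gamma_*^1,\qquad Z=-\ii\gamma_*^1\gamma_*^2
\]
satisfy the Pauli relations and commute with $H_{\rm wire}$. The Hilbert space of the wire is thus the tensor product of this \emph{encoded qubit} and a factor on which $H_{\rm wire}$ acts.

For odd $r$, the \emph{tap} of $X$ at the rung $r$ is $-\ii\frac{n+1}2\gamma_r^2\gamma_r^3$, and similarly for $Y$ and $Z$. A tap equals the encoded Pauli matrix plus a linear combination of products of two modes of different species, at least one of which has non-zero frequency.

\paragraph{Layout.}
All wires and stations lie in the plane of the frames and avoid the interiors of the $N$ blocks. The box $\Lambda$ consists of the array and four margins. The left and right margins have width $O(\sqrt k)$, the bottom margin has height $Lk^{26}$, and the top margin has height $L$. All these sizes are taken divisible by $L$. In the other $d-2$ directions, $\Lambda$ has thickness $L$. Since $R\ge k^{27}$, we have $NL^d/|\Lambda|\to1$. The stations extend into the right margin.

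Give each central term its own horizontal line in the bottom margin, and place the term at the right end of this line. The terms of a family receive consecutive lines. The wire of a probe goes around the frame of its block. Every other wire follows a vertical \emph{track}:
\begin{itemize}
\item The track of a column label is the vertical line through its gates, over the full height of $\Lambda$.
\item The row labels and the common qubits have distinct tracks of full height in the left margin.
\item The remaining qubits of a family have distinct tracks in the left margin, which span only the lines of that family. All families use the same $(\log k)^C$ vertical lines for this purpose.
\end{itemize}
From its track, a wire makes an excursion, out and back, along the line of each central term in which it occurs. The wires of the row labels and of $\tau,X_1,\dots,X_5$ also make one excursion along the upper line of each row in which they occur.

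Every term of \eqref{H1} is now placed at a site visited by all the wires it involves. Each horizontal line carries at most $61$ excursions. The total number of visits to any site is therefore bounded by an absolute constant. Give a wire two rungs per visit, except for one rung at its last visit. Then $n$ is odd, $n\le k^C$, and each visit contains an odd rung. The number of qubits needed at a site is bounded by an absolute constant, which we take as $q_0$.

\subsection{Proof of Theorem~\ref{finite}}

Let $H_{\rm w}$ be the sum of the wire Hamiltonians. We regard $H_0$ and $H_1$ as acting on the encoded qubits, so both commute with $H_{\rm w}$.

Let $\hat H_0$ be obtained from $H_0$ by replacing each $g(Z+\bar aX)$ by $g(Z+aX)$, and then $Z$ and $X$ by their taps at the port of $a$. Let $\hat H_1$ be obtained from $H_1$ by replacing $A_{r\lambda}$ by $\hat A_{r\lambda}$, expanding the central terms in Pauli matrices, and replacing every encoded Pauli matrix by its tap at the site of the term. We define
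\[
H=H_{\rm w}+\hat H_0+\kappa^3\hat H_1 .
\]
This is a nearest-neighbor Hamiltonian that agrees with the $h^{(i)}$ inside the interiors. The terms containing taps have total norm at most $k^C\kappa^2$. We take all couplings $J_a$ in $[c_1,2c_1]$, where $c_1$ is a small absolute constant. For large $k$, all bond terms then have norm at most one.

Set $M=H_0+H_{\rm w}$, $V_1=\hat H_0-H_0$ and $V_2=\kappa^3(\hat H_1-H_1)$, so that
\[
H=M+\kappa^3H_1+V_1+V_2 .
\]
Expand all taps in normal modes. Each resulting product commutes with all but boundedly many of the mutually commuting summands of $H_0$. It is therefore a sum of boundedly many operators with definite frequencies for $M$. In this way, $V_1$ and $V_2$ become sums of at most $k^C$ components, of norm at most $k^C\kappa^2$ and $k^C\kappa^3$ respectively.

Consider a component that contains a non-zero mode. Its frequency is an affine function of the couplings $J_a$. Each species of each wire occurs in it at most once, so some coefficient of this function has modulus at least $k^{-C}$. Choose all the couplings independently and uniformly in $[c_1,2c_1]$. By a union bound, they can be fixed so that all these frequencies have modulus at least $k^{-C}$, with a larger $C$.

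The other components of $V_1$ come from $g(a-\bar a)X$. Their frequencies are $E_j-E_{j'}+O(g)$ with $j\neq j'$. The other components of $V_2$ have frequencies of modulus at least $cg=c\kappa^2$, by \eqref{freq}. Hence $V_n=\ii[M,\Theta_n]$, with $\|\Theta_1\|\le k^C\kappa^2$ and $\|\Theta_2\|\le k^C\kappa$.

Apply Lemma~\ref{elim} first to $V_1$ and then to $V_2$. This gives
\[
\|\e^{\ii tH}-\e^{\ii t(M+\kappa^3H_1)}\|\le k^C(\kappa+|t|\kappa^4).
\]
By \eqref{freq}, we have $\|[M,H_1]\|\le k^C2^{-K}$, and so
\[
\|\e^{\ii t(M+\kappa^3H_1)}-\e^{\ii t\kappa^3H_1}\e^{\ii tM}\|\le k^Ct^2\kappa^32^{-K}.
\]
Let $T_0=T_1\kappa^{-3}$. For $|t|\le T_0$, the sum of the two errors is at most $k^C(T_1\kappa+T_1^2\kappa^{-3}2^{-K})$. This is $o(1)$, by \eqref{param} and the bound on $T_1$. Since $M$ commutes with $F$, we conclude that
\[
\cR_{T_0}(H)=\cR_{T_1}(H_1)+o(1)=o(1).
\]
Since $F\ge0$, we also have $\cR_T(H)\le2\cR_{T_0}(H)$ for all $T\ge T_0$.

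Now let $\rho=N^{-1}\sum_i\bar\omega_T^{(i)}$. The diagonal part of $\rho$ is the expectation in $\bar\omega_T$ of the empirical distribution $p$, and $e(p)=N^{-1}\sum_ih^{(i)}$. This diagonal part is therefore within $\bar\omega_T(F)=o(1)$ of $\int\rho_e\,\mathsf m(\dd e)$.

Finally, let $A$ be an operator on the $i$-th block with zero diagonal and $\|A\|\le1$. Then $A=\ii[h^{(i)},A']$ for an operator $A'$ on that block with $\|A'\|\le C$. Moreover, $\|[H-h^{(i)},A']\|\le k^C\kappa^2$. Hence $|\bar\omega_T(A)|\le C/T+k^C\kappa^2=o(1)$. All estimates are uniform in $\omega$ and $T\ge T_0$, so \eqref{fin} holds for large $k$.\qed

\section{Approach to thermal equilibrium}\label{sec5}

\subsection{The generic set}

An \emph{$n$-model} consists of an admissible $h$ with $L$ divisible by $n!$, together with data $\Lambda,H,T_0$ given by Theorem~\ref{finite} for $\epsilon=1/n$, where we take $T_0\ge n$. Let $\Phi^H\in\cB$ be the periodic interaction obtained by tiling $\ZZ^d$ with decoupled copies of $(\Lambda,H)$. Only a fraction $O(1/n)$ of the bonds lie outside the interiors. Therefore
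\begin{equation}\label{close}
\|\Phi^H-\Psi_h\|\le\frac{C_d}n,\qquad
\Big\|\frac H{|\Lambda|}-\frac1{NL^d}\sum_ih^{(i)}\Big\|\le\frac{C_d}n .
\end{equation}

By \eqref{cont}, there is an open ball around $\Phi^H$, of radius at most $2^{-n}/(T_0|\Lambda|)$, whose elements $\Phi$ satisfy
\begin{equation}\label{ball}
\dist(\nu\circ\tau_\Phi^t,\nu\circ\tau_{\Phi^H}^t)\le1/n\qquad(\nu\in\SI,\ 0\le t\le nT_0).
\end{equation}
Let $\mathcal O_n$ be the union of these balls over all $n$-models. Let $\mathcal O$ be the set of $\Phi$ for which the energy of the tracial state is interior to the range of $e_\Phi$. This set is open, and it contains $\Psi_h$ for every admissible $h$. By Proposition~\ref{dense}, \eqref{close} and Baire's theorem,
\[
\cG=\mathcal O\cap\bigcap_{n_0}\bigcup_{n\ge n_0}\mathcal O_n
\]
is a dense $G_\delta$.

From now on we fix $\Phi\in\cG$. For infinitely many $n$, it lies in the ball of an $n$-model $(h_n,\Lambda_n,H_n,T_n)$. All limits below are taken along these $n$. We have $\Psi_{h_n}\to\Phi$.

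For a state $\omega$ on $\fA_{\Lambda_n}$ and a periodic local observable $A$, put
\[
\langle A\rangle_\omega=\frac1{|\Lambda_n|}\sum_x\omega(\varphi^x(A(x))),
\]
where the sum runs over the translates supported in $\Lambda_n$.

\begin{lemma}\label{limit}
Let $\omega_n$ be states on $\fA_{\Lambda_n}$, and let $\bar\omega_n$ be their time averages under $H_n$ over $[0,t_n]$, where $t_n\ge T_n$. Every subsequence has a further subsequence along which, for some probability measure $\mathsf M$ on $\Sth(\Phi)$,
\[
\langle A\rangle_{\bar\omega_n}\to\int\mu(A)\,\mathsf M(\dd\mu),\qquad
\omega_n\big((H_n/|\Lambda_n|-e)^2\big)\to\int(e_\Phi(\mu)-e)^2\,\mathsf M(\dd\mu)
\]
for all periodic local $A$ and all $e\in\mathbb R$.
\end{lemma}

\begin{proof}
Let $\mu_{n,e}\in\SI$ be the product of the Gibbs states $\rho_e$ of $h_n$ on all translates of the block, and of the trace on the remaining qubits. Let $n'$ be the number of remaining qubits per period cell.

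For any $\nu\in\SI$, let $\rho$ be the density matrix of the block in $\EE[\nu_\xi\mid\xi\in L\Omega]$. Then $L^de_{\Psi_{h_n}}(\nu)=\tr(\rho h_n)$. By subadditivity and concavity, $L^ds(\nu)\le S(\rho)+n'\log2$, with equality for $\nu=\mu_{n,e}$. The finite-dimensional Gibbs variational principle thus gives $\mu_{n,e}\in\Sth(\Psi_{h_n})$.

Let $\mathsf M_n$ be the image under $e\mapsto\mu_{n,e}$ of the measure $\mathsf m$ in \eqref{fin}. For large $n$, the period of $A$ divides $L$, and all but a fraction $o(1)$ of the translates of $A$ are supported in an interior. Hence \eqref{fin} gives
\[
\langle A\rangle_{\bar\omega_n}=\int\mu(A)\,\mathsf M_n(\dd\mu)+o(1).
\]
By \eqref{close} and the conservation of $H_n$,
\[
\omega_n\big((H_n/|\Lambda_n|-e)^2\big)=\int(e_\Phi(\mu)-e)^2\,\mathsf M_n(\dd\mu)+o(1).
\]
Let $\mathsf M$ be a weak limit point of the measures $\mathsf M_n$. By Lemma~\ref{thermo}(ii), it is supported on $\Sth(\Phi)$.
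\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $\Omega_n$ be the closure in $\Omega$ of the period lattice of the tiling by $\Lambda_n$. It is a subgroup of index $|\Lambda_n|$. For $\omega\in\SI$, let $\omega_n$ be the restriction of $\EE[\omega_\xi\mid\xi\in\Omega_n]$ to $\fA_{\Lambda_n}$. By covariance, for every periodic local $A$,
\begin{equation}\label{emp}
\omega(A)=\langle A\rangle_{\omega_n}+o(1),
\end{equation}
uniformly in $\omega$. For $\xi\in\Omega_n$, the dynamics of $\Phi^{H_n}$ leaves $\fA_{\Lambda_n}$ invariant and is generated there by $H_n$. Combining this with \eqref{ball} and \eqref{emp}, we obtain
\begin{equation}\label{avg}
\bar\omega_{t_n}(A)=\langle A\rangle_{\bar\omega_n}+o(1)\qquad\text{for }t_n\in[T_n,nT_n].
\end{equation}
The left-hand side refers to the dynamics of $\Phi$.

\medskip\noindent{\bf(i)} If $\omega$ is stationary, the left-hand side of \eqref{avg} equals $\omega(A)$. Lemma~\ref{limit} then gives $\omega=\int\mu\,\mathsf M(\dd\mu)$.

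\medskip\noindent{\bf(ii)} Let $\cT=\bigcup_n[T_n,nT_n]$, which has upper density one. Let $\omega$ be ergodic, and set $e=e_\Phi(\omega)$. Choose a periodic $\Psi\in\cB$ and an integer $\ell$, and put $A=m_\ell(E(\Psi))$. The operator $H_n/|\Lambda_n|$ is within $\|\Phi-\Psi\|+o(1)$ of the average of the translates $\varphi^x(A(x))$ supported in $\Lambda_n$. By convexity of the square and \eqref{emp},
\[
\limsup_n\,\omega_n\big((H_n/|\Lambda_n|-e)^2\big)^{1/2}\le\omega\big((A-e)^2\big)^{1/2}+\|\Phi-\Psi\|.
\]
By ergodicity, the limit of the right-hand side as $\ell\to\infty$ is at most $2\|\Phi-\Psi\|$, which is arbitrarily small. The measure $\mathsf M$ of Lemma~\ref{limit} is therefore supported on $\Sth(\Phi,e)$. By Lemma~\ref{thermo}(i), its barycenter lies in this set. The claim now follows from \eqref{avg}.

\medskip\noindent{\bf(iii)} Given $\xi$, let $y_n\in-\Lambda_n$ be determined by $\xi+y_n\in\Omega_n$. We use the boxes $\Lambda_n+y_n$. Translated back by $y_n$, their Hamiltonians are $H_{\Lambda_n}(\xi+y_n)$. The point $\xi+y_n$ is uniformly distributed on $\Omega_n$, so
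\[
\EE\|H_{\Lambda_n}(\xi+y_n)-H_n\|\le|\Lambda_n|\,\|\Phi-\Phi^{H_n}\|\le2^{-n}/T_n .
\]
Consequently $T_n\|H_{\Lambda_n}(\xi+y_n)-H_n\|\to0$ for almost every $\xi$.

Fix such a $\xi$, and let $\omega_n$ be the vector state of the translated eigenvector $\psi_n$. By Duhamel's formula, it differs by $o(1)$ in norm from its time average under $H_n$ over $[0,T_n]$. Moreover, $\omega_n((H_n/|\Lambda_n|-e)^2)\to0$. The functional in Theorem~\ref{main}(iii) equals $\langle A\rangle_{\omega_n}$ for large $n$. Lemmas~\ref{limit} and~\ref{thermo}(i) complete the proof.\qed

\subsection{Proof of Corollary~\ref{cor}}

{\bf(i)} Let $e_0$ be the energy of the tracial state. Since $\Phi\in\mathcal O$, the tracial state is the only element of $\Sth(\Phi,e_0)$.

Let $\nu\in\SI$ have energy $e_0$. Let $\nu^L$ be the periodic product of copies of the restriction of $\EE[\nu_\xi\mid\xi\in L\Omega]$ to $[0,L)^d$. These states are ergodic, and they converge to $\nu$ along $L=n!$. By Theorem~\ref{main}(ii), there are thermal states $\mu^L$ that agree with $\nu^L$ on $A$ and on $E(\Phi)$. By Lemma~\ref{thermo}(ii), they converge to the tracial state.

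Thus the affine function $\nu\mapsto\nu(A)$ is constant on $\{e_\Phi=e_0\}$. Since $e_0$ is interior to the range of $e_\Phi$, this function is an affine function of $e_\Phi$.

\medskip\noindent{\bf(ii)} Since $\omega$ is not thermal, its energy is interior to the range of $e_\Phi$, and it does not maximize the entropy at this energy. By Theorem~\ref{main}(ii) and Lemma~\ref{thermo}(i), $\omega_+$ does.\qed

\end{document}
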